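\documentclass[5p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,url}

\newcommand{\NP}{{\bf NP}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{fact}[theorem]{\bf Fact}
\newtheorem{definition}[theorem]{\bf Definition}

\begin{document}

\title{The Threshold of Perturbation Resilience for $k$-Median and $k$-Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A clustering instance is $\alpha$-perturbation resilient if its optimal clustering survives every change of the distances by factors between $1$ and $\alpha$. Awasthi, Blum and Sheffet showed that such instances are easy when $\alpha$ is a large enough constant. They asked how small $\alpha$ can be, and whether smaller values at least allow better approximation than in the worst case. For $k$-median and $k$-means, hardness has been known only for an unspecified $\alpha$ slightly above $1$. We show that in general metrics there is a sharp threshold, at $1+2/e\approx1.736$ for $k$-median and at $\sqrt{1+8/e}\approx1.986$ for $k$-means. Above it, we find the optimal clustering exactly in time $k^{O(k)}\mathrm{poly}(n)$. Below it, assuming the randomized Exponential Time Hypothesis, no algorithm running in time $f(k)\,\mathrm{poly}(n)$ can even beat the worst-case approximation ratio. Against polynomial time, the lower bound needs only that \NP\ has no randomized quasi-polynomial algorithms. We also prove explicit lower bounds for metrics without Steiner points.
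\end{abstract}

\maketitle

\section{Introduction}

The $k$-median and $k$-means problems ask for $k$ centers that minimize the sum of the distances, or of the squared distances, from the data points to their nearest centers. In general metrics it is \NP-hard to approximate them to within factors better than $1+2/e$ and $1+8/e$ \cite{Feige98,GK99,JMS02}. Both factors can be approached in time $f(k)\,\mathrm{poly}(n)$ \cite{CGKLL19}, and a recent preprint approaches the first in polynomial time \cite{OAI26}.

Bilu and Linial \cite{BL12} suggested that the instances worth solving are those whose optimum does not depend on the exact numbers in the input, and that these may be easy. Awasthi, Blum and Sheffet \cite{ABS12} confirmed this for center-based clustering. They recover the optimum if it is resilient to perturbations by a factor of $2+\sqrt3$, or by a factor of $3$ when centers must be data points. They closed by asking how far these factors can be lowered, and whether a resilience too weak for exact recovery still yields an approximation ratio better than the worst-case one. The algorithms have since been improved, but to our knowledge no explicit factor $\alpha>1$ has been shown insufficient for either objective.

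In this paper we show that in general metrics the two questions are governed by one constant, the approximation threshold itself. Below this constant resilience gives no advantage in approximation. Above it, the exact optimum can be found in fixed-parameter time.

\subsection{Main Result}

We first fix the model. Let $z$ be a fixed positive integer; $z=1$ gives $k$-median and $z=2$ gives $k$-means.

\begin{definition}
An \emph{instance} consists of a set $P$ of $n$ data points, a finite set $F$ of candidate centers, a metric $d$ on $P\cup F$, and an integer $k\le n$. A \emph{clustering} is a partition of $P$ into at most $k$ parts. Its cost is the sum over its parts $C$ of $\min_{f\in F}\sum_{p\in C}d(p,f)^z$.
\end{definition}

We speak of \emph{general metrics} when $F$ is arbitrary, and of metrics \emph{without Steiner points} when $F=P$. Distances are integers written in binary. The next definition is that of \cite{BL12,ABS12}.

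\begin{definition}
An \emph{$\alpha$-perturbation} of $d$ is any function $d'$ on ordered pairs with $d\le d'\le\alpha d$. An instance is \emph{$\alpha$-perturbation resilient} if the same clustering is the unique optimum under every $\alpha$-perturbation.
\end{definition}

As in \cite{ABS12}, $d'$ is not required to be a metric. We use two complexity assumptions, of which the second implies the first.
\begin{itemize}
\item[(A1)] \NP\ does not have randomized algorithms running in time $2^{\mathrm{polylog}(N)}$ on inputs of length $N$.
\item[(A2)] (Randomized ETH.) For some $c>0$, 3SAT on $N$ variables has no randomized algorithm running in time $O(2^{cN})$.
\end{itemize}
We write $\mathrm{poly}$ for a polynomial in the input length.

\begin{theorem}
\label{thm:main}
Let $\rho=1+(3^z-1)/e$ and fix $\alpha>1$.
\begin{itemize}
\item[(a)] If $\alpha^z>\rho$, a randomized algorithm finds the optimal clustering of every $\alpha$-perturbation resilient instance, with high probability, in time $k^{O(k)}\mathrm{poly}$.
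\item[(b)] If $\alpha^z<\rho$, then for every $\eps>0$, no randomized algorithm finds a clustering of cost at most $(\rho-\eps)\OPT$ on all $\alpha$-perturbation resilient instances, either in polynomial time, assuming (A1), or in time $f(k)\,\mathrm{poly}$ for any function $f$, assuming (A2).
\end{itemize}
\end{theorem}

Part (a) makes no assumption on the sizes or the relative costs of the clusters. Its running time is polynomial for $k=O(\log n/\log\log n)$, but not for all $k$. Thus the theorem determines the threshold of exact recovery for fixed-parameter algorithms, and bounds it from below for polynomial-time algorithms.

For $k$-median we also get two tight statements about polynomial time with unrestricted $k$. Their upper bounds, and nothing else in this paper, use the main theorem of \cite{OAI26}: for every fixed $\eps>0$, $k$-median in general metrics has a polynomial-time $(1+2/e+\eps)$-approximation. Call a center \emph{good} for an optimal cluster if it serves the whole cluster at no more than $\alpha^z$ times the cluster's optimal cost.

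\begin{corollary}
\label{cor:poly}
Consider $\alpha$-perturbation resilient $k$-median instances, and assume (A1).
\begin{itemize}
\item[(i)] If $\alpha<1+2/e$, the infimum of the approximation ratios attainable in polynomial time is $1+2/e$.
\item[(ii)] Finding $k$ centers that include good centers for clusters carrying a constant fraction of $\OPT$ is possible in polynomial time if $\alpha>1+2/e$, and is impossible for every positive constant if $\alpha<1+2/e$.
\end{itemize}
\end{corollary}

Theorem~\ref{thm:main}(a) applies in particular when there are no Steiner points. In that case we prove a smaller lower bound, which is $1+1/e\approx1.368$ for $k$-median and $\sqrt{1+3/e}\approx1.450$ for $k$-means.

\begin{theorem}
\label{thm:finite}
If $\alpha^z<1+(2^z-1)/e$, then $\alpha$-perturbation resilient instances without Steiner points cannot be solved exactly in polynomial time, assuming (A1), or in time $f(k)\,\mathrm{poly}$, assuming (A2).
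\end{theorem}

The algorithm, given in Section~\ref{sec:algorithm}, repeatedly improves a set of centers. By resilience, the current solution pays a factor $\alpha^z$ on the clusters it has missed, so it suffices to recompute those clusters to within a factor close to $\rho$. The difficulty is that they may carry an exponentially small share of the cost, and we do not know which points belong to them. We solve a convex program whose optimality condition either yields the improvement or tells us where to sample such a point.

For the lower bound, a gap between satisfiable and unsatisfiable formulas is not enough. Every competitor of the optimum must lose a factor close to $\rho$ on the points that it reassigns, even if it changes a single center. In Section~\ref{sec:labels} we build a proof system with one solution, in which wrong answers almost never agree. In Section~\ref{sec:hard} we deduce a version of Feige's $1-1/e$ bound that holds at every distance from the optimum.

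\subsection{Related work}

Without Steiner points, the factor $3$ of \cite{ABS12} was lowered to $1+\sqrt2$ by Balcan and Liang \cite{BLiang16} and to $2$ by Angelidakis, Makarychev and Makarychev \cite{AMM17}. Local search solves $(3+\eps)$-resilient $k$-median instances \cite{CS17,BW17,MM20}. These algorithms run in polynomial time for all $k$. For $k$-center the factor $2$ is tight \cite{BHW20}.

For $k$-median, the lower bounds of $3-\eps$ in \cite{ABS12} and $2-\eps$ in \cite{BR14} concern center proximity, a weaker condition, and do not apply to resilient instances. Angelidakis \cite{Ang18} gave resilient instances on which the standard linear program is fractional. The closest result to our lower bound is due to Friggstad, Khodamoradi and Salavatipour \cite{FKS19}. They proved hardness of $(1+\eps_0)$-stable discrete Euclidean $k$-means for some $\eps_0>0$, under a PCP hypothesis later established by Paradise \cite{Par21}. They also showed that every $\alpha>1$ suffices in doubling metrics.

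We borrow several techniques. Perturbing in favor of the current solution is the usual first step in analyzing local search under resilience \cite{CS17,FKS19,MM20}. Confining each center to a ball around a nearby data point comes from Cohen-Addad et al.\ \cite{CGKLL19}, and our convex objective is the Poisson relaxation of coverage used by Dughmi, Roughgarden and Yan \cite{DRY11}. The lower bound uses Feige's partition systems \cite{Feige98}, the idea of a canonical proof \cite{GS06,Par21}, vanishing certificates as in \cite{BS08}, and the parallel encoding of blocks of variables as in \cite{GLRSW24}.

\section{Proof of Main Theorem}

Throughout, $\beta=\alpha^z$ and $c(p,f)=d(p,f)^z$. For $A\subseteq P$ and $S\subseteq F$ we write $\cost(A,S)=\sum_{p\in A}\min_{f\in S}c(p,f)$ and $\cost(S)=\cost(P,S)$.

\subsection{Properties of Resilient Instances}

Fix an $\alpha$-perturbation resilient instance. Splitting a part never increases the cost, so the unique optimal clustering has exactly $k$ parts $C_1,\dots,C_k$. Let $o_i$ be an optimal center of $C_i$. In this subsection and the next, hidden constants depend only on $z$ and $\alpha$.

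Resilience fixes the partition but not its centers. We therefore compare a solution $S$ with the optimal partition served by suitably chosen centers $t_i$. The set $J$ below indexes the clusters that $S$ has missed.

\begin{lemma}
\label{lem:missed}
Let $S$ be a nonempty set of at most $k$ centers. There are $J\subseteq[k]$ and good centers $t_1,\dots,t_k$ for $C_1,\dots,C_k$, with $t_i=o_i$ for $i\in J$ and $t_i\in S$ for $i\notin J$, such that
\begin{align*}
\Gamma&:=\cost(S)-\textstyle\sum_i\cost(C_i,t_i),\\
\Delta&:=\textstyle\sum_{i\in J}\cost(C_i,o_i)
\end{align*}
satisfy
\[
\Delta\le\frac{\Gamma}{\beta-1},\qquad
\sum_{i\in J}\cost(C_i,S)\le\frac{\beta\,\Gamma}{\beta-1}.
\]
\end{lemma}
\begin{proof}
Let $\sigma(p)$ be a nearest center to $p$ in $S$. Let $d'$ equal $d$ on the pairs $(p,\sigma(p))$ and $\alpha d$ elsewhere. Let $t_i$ be an optimal center of $C_i$ under $d'$. The $d'$-cost of serving $C_i$ from $o_i$ is at most $\beta\,\cost(C_i,o_i)$, so $t_i$ is good. Every center outside $S$ has $d'$-cost at least $\beta\,\cost(C_i,o_i)$, so we may assume that $t_i\in S$ or $t_i=o_i$. Put $J=\{i:t_i\notin S\}$.

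Write $t(p)=t_i$ for $p\in C_i$. Let $Q=\{p:\sigma(p)\ne t(p)\}$ and $X=\sum_{p\in Q}c(p,t(p))$. The set $Q$ contains $C_i$ for all $i\in J$, so $\Delta\le X$. Under $d'$ the optimal clustering costs $\sum_i\cost(C_i,t_i)+(\beta-1)X$, and the partition given by $\sigma$ costs at most $\cost(S)$. Hence $(\beta-1)X\le\Gamma$. Finally, $\sigma$ and $t$ coincide outside $Q$, so $\cost(Q,S)=\Gamma+X\le\beta\Gamma/(\beta-1)$.
\end{proof}

Let $\delta_i=\cost(C_i,t_i)-\cost(C_i,o_i)$, and number the clusters so that $\delta_1$ is largest. \emph{From now on we replace $t_1$ by $o_1$}, leaving $J$, $\Gamma$, $\Delta$ and $\delta_1$ as they were. With $U=\sum_i\cost(C_i,t_i)$ we then have
\begin{equation}
\label{eq:gap}
\begin{split}
\cost(S)&=U+\Gamma+\delta_1,\\
\cost(S)-\OPT&\le\Gamma+k\delta_1.
\end{split}
\end{equation}

\begin{definition}
A \emph{ball system} is a list of $k$ pairs $(u_i,R_i)$, with $u_i\in P\cup F$ and $R_i\ge0$, such that each ball $B_i=\{f\in F:d(u_i,f)\le R_i\}$ is nonempty. It is \emph{valid} if $t_i\in B_i$ for all $i$ and $R_i=0$ for all $i\notin J$.
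\end{definition}

\begin{corollary}
\label{cor:balls}
Given $S$, we can list $|F|^3(k(\log_2n+3))^k$ or fewer ball systems, one of which is valid and satisfies $\sum_i|C_i|R_i^z=O(\Gamma)$.
\end{corollary}
\begin{proof}
Enumerate $u_1\in F$, the points $u_2,\dots,u_k\in S$, a distance $\bar R$ between two candidates, and radii from the set $\{0\}\cup\{2^{-h}\bar R:0\le h\le\lceil\log_2n\rceil\}$.

The required system has $\bar R=\max_{i\in J}d(o_i,S)$, or $\bar R=0$ if $J$ is empty. For $i=1$ and for $i\notin J$ it uses $(t_i,0)$. For the other $i$, the point $u_i$ is nearest to $o_i$ in $S$, and $R_i$ is the smallest allowed radius that is at least $d(o_i,S)$. Thus $R_i\le\max\{2d(o_i,S),\bar R/n\}$.

For each $p\in C_i$ we have $d(o_i,S)\le d(p,o_i)+d(p,S)$. Lemma~\ref{lem:missed} therefore gives $\sum_{i\in J}|C_i|\,d(o_i,S)^z=O(\Gamma)$. In particular $n(\bar R/n)^z\le\bar R^z=O(\Gamma)$, and the bound follows.
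\end{proof}

\subsection{The Algorithm}
\label{sec:algorithm}

Assume $\beta>\rho$, and let $\eps\in(0,1)$ be a small rational constant, fixed below. Given a ball system, put
\[
\pi_p=\min_i\,(d(p,u_i)+R_i)^z .
\]
Any choice of one center from each ball serves $p$ at cost at most $\pi_p$. The next lemma makes such a choice, and bounds the loss at each point in two ways. One bound gives the factor $1/e$. The other is a weight that we can compute.

\begin{lemma}
\label{lem:round}
Given a ball system, we can compute in polynomial time a set $S'$ of at most $k$ centers and weights $w_p\ge0$ such that
\begin{equation}
\label{eq:weights}
\cost(S')+\sum_pw_p\le\sum_p\pi_p .
\end{equation}
If the system is valid then, with $a_p=c(p,t_i)$ for $p\in C_i$,
\begin{equation}
\label{eq:loss}
\cost(S')\le U+\eps+\sum_p\min\Big\{w_p,\frac{(\pi_p-a_p)_+}{e}\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
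Let $y$ consist of a probability distribution $y_i$ on each $B_i$. Define
\begin{align*}
m_p(\tau)&=\sum_iy_i(\{f:c(p,f)\le\tau\}),\\
\Phi(y)&=\sum_p\int_0^{\pi_p}e^{-m_p(\tau)}\,d\tau .
\end{align*}
The function $\Phi$ is a nonnegative combination of polynomially many exponentials of linear forms, so it is convex. Put $\Pi=\sum_p\pi_p$ and $\theta=\eps/(1+k^2\Pi)$. By the ellipsoid method \cite{GLS88}, compute $y$ that minimizes $\Phi$ to within $\theta^2$.

Draw one center from each $y_i$ independently. The probability that $p$ pays more than $\tau$ is at most $e^{-m_p(\tau)}$, and it is zero for $\tau\ge\pi_p$. So the expected cost is at most $\Phi(y)$, and the method of conditional expectations finds $S'$ with $\cost(S')\le\Phi(y)$. Set
\[
w_p=\int_0^{\pi_p}m_p(\tau)\,e^{-m_p(\tau)}\,d\tau .
\]
Since $(1+m)e^{-m}\le1$, we get \eqref{eq:weights}. (The weights are used only for sampling, where a constant relative precision is enough.)

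Now let the system be valid, let $y^*_i$ be the point mass at $t_i$, and let $m_p^*$ be the corresponding functions. The function $\phi(s)=\Phi(y+s(y^*-y))$ has $\phi''\le k^2\Pi$ on $[0,1]$, and $\phi(\theta)\ge\phi(0)-\theta^2$. Hence $\phi'(0)\ge-\theta(1+k^2\Pi)=-\eps$, and so
\begin{align*}
\Phi(y)&\le\eps+\phi(0)+\phi'(0)\\
&=\eps+\sum_p\int_0^{\pi_p}(1+m_p-m_p^*)\,e^{-m_p}\,d\tau .
\end{align*}
For $\tau<a_p$ the integrand is at most $1$. For $\tau\ge a_p$ we have $m_p^*\ge1$, so the integrand is at most $m_pe^{-m_p}\le1/e$. As $\sum_pa_p=U$, this proves \eqref{eq:loss}.
\end{proof}

The algorithm appears in Figure~\ref{fig:alg}. It never needs to know $J$ or $\Gamma$.

\begin{figure*}[ht]
\fbox{\begin{minipage}{0.95\textwidth}
Start with any nonempty set $S$ of at most $k$ centers, and repeat the following round.
\begin{enumerate}
\item Choose a uniformly random ball system from the list of Corollary~\ref{cor:balls}.
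\item Repeat $T=O(k/\eps^2)$ times: compute $S'$ and $w$ by Lemma~\ref{lem:round} and record $S'$; draw a point $p$ with probability proportional to $w_p$ and a uniform index $i\in[k]$; replace $(u_i,R_i)$ by $(p,R_i/(1+\eps))$. Stop early if all weights vanish or a ball becomes empty.
\item Replace $S$ by the cheapest recorded set, if that is cheaper.
\end{enumerate}
After the last round, assign each point to a nearest center in $S$.
\end{minipage}}
\caption{\label{fig:alg}\small Exact clustering of $\alpha$-perturbation resilient instances when $\alpha^z>\rho$.}
\end{figure*}

\begin{lemma}
\label{lem:progress}
Let $\kappa=\frac{\beta-\rho}{2(\beta-1)}$. For small enough $\eps$, with probability at least $|F|^{-3}(2k\log_2 (2n))^{-O(k)}$ a round multiplies $\cost(S)-\OPT$ by at most $1-\kappa/k$.
\end{lemma}
\begin{proof}
By \eqref{eq:gap}, it is enough to record a set with
\begin{equation}
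\label{eq:goal}
\cost(S')\le U+(1-\kappa)\Gamma .
\end{equation}
Suppose that Step~1 chooses the system of Corollary~\ref{cor:balls}, and consider an iteration of Step~2 in which the system is still valid. Radii only decrease, so $\sum_i|C_i|R_i^z=O(\Gamma)$. For $p\in C_i$, validity gives
\begin{equation}
\label{eq:backup}
\pi_p\le(d(p,t_i)+2R_i)^z .
\end{equation}
Thus $\pi_p\le a_p$ if $i\notin J$. Since $\Delta=O(\Gamma)$, it follows that $\sum_p\pi_p\le U+O(\Gamma)$.

Assume that \eqref{eq:goal} fails in this iteration. Then $\cost(S')>U$, so \eqref{eq:weights} gives $\sum_pw_p=O(\Gamma)$ and $\Gamma>0$. As $\Gamma$ is an integer, $\Gamma\ge1$. Call $p\in C_i$ \emph{useful} if
\[
d(p,t_i)\le\frac{R_i}{1+\eps}\quad\text{and}\quad|C_i|R_i^z>\frac{\eps\Gamma}{k}.
\]
We bound the contribution of the other points to the sum in \eqref{eq:loss}. Only clusters with $i\in J$ contribute. If $p$ fails the first condition, then $\pi_p\le(3+2\eps)^za_p$ by \eqref{eq:backup}. Such points contribute at most
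\[
\frac{(3+2\eps)^z-1}{e}\,\Delta\le(\rho-1)\Delta+O(\eps\Gamma).
\]
If $p$ fails only the second condition, then $\pi_p\le3^zR_i^z$. Such points contribute at most $3^z\eps\Gamma$. By Lemma~\ref{lem:missed}, $(\rho-1)\Delta\le(1-2\kappa)\Gamma$. Therefore
\[
\cost(S')\le U+(1-2\kappa+O(\eps))\Gamma+\sum_{p\text{ useful}}w_p .
\]
Fix $\eps$ so that the $O(\eps)$ term is at most $\kappa/2$. Since \eqref{eq:goal} fails, the useful points have weight at least $\kappa\Gamma/2$, which is a constant fraction of the total. With probability $\Omega(1/k)$ we draw a useful point together with the index of its cluster. In that case the new system is valid.

Each such draw divides $R_i$ by $1+\eps$ for a cluster with $|C_i|R_i^z>\eps\Gamma/k$. Using $\log_{1+\eps}x\le2x/\eps$ and the initial radii, the number of such draws is at most
\[
\sum_i\Big(1+\frac2\eps\cdot\frac{k|C_i|R_i^z}{\eps\Gamma}\Big)=O(k/\eps^2).
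\]
Take $T$ larger than this. Then, given the right choice in Step~1, \eqref{eq:goal} holds in some iteration with probability $\Omega(1/k)^T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
The gap $\cost(S)-\OPT$ is an integer with polynomially many bits, and it never increases. So it vanishes after polynomially many rounds that succeed in the sense of Lemma~\ref{lem:progress}. With high probability these occur within $(2k\log_2(2n))^{O(k)}\mathrm{poly}$ rounds. This is $k^{O(k)}\mathrm{poly}$, by the standard bound $(\log n)^{O(k)}\le k^{O(k)}\cdot O(n)$. Once $\cost(S)=\OPT$, the partition returned is optimal.
\end{proof}

\subsection{A Proof System with One Solution}
\label{sec:labels}

We turn to the lower bounds. We reduce from 3SAT under the promise of at most one satisfying assignment. This problem has no randomized quasi-polynomial algorithm under (A1) \cite{VV86}. Under (A2), there is $c>0$ for which it has no randomized $O(2^{cN})$-time algorithm \cite{CIKP08}.

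Let $\varphi$ be such a formula on $N$ variables. Let $m\ge1$ be a parameter, put $M=3m$, and let $\FF$ be the field of prime order $q>2M$, where $q$ is chosen below. Split the variables into $2^m$ blocks of size $b=\lceil N/2^m\rceil$, indexed by $\{0,1\}^m$. We pad with variables forced to $0$ by unit clauses.

A point $\xi\in\{0,1\}^M$ names three blocks. Consider the following conditions on $Y\in\FF^{3b}$: it is a Boolean assignment to the three blocks, it is consistent if a block is repeated, and it satisfies all clauses within these blocks. These are polynomial equations of degree at most $3$. Let $V_\xi(Y)$ be a vector of $b'=3b+M+2$ random linear combinations of them. By a union bound, with probability at least $3/4$ every $V_\xi$ has the same zeros as its original system. We check this by exhaustive search and resample if necessary. Let $V(x,Y)$ be multilinear in $x\in\FF^M$ with $V(\xi,Y)=V_\xi(Y)$.

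A \emph{certificate} consists of polynomial maps $X^1,X^2,X^3$ from $\FF^M$ to $\FF^b$ and $Q_1,\dots,Q_M$ from $\FF^M$ to $\FF^{b'}$, all of degree at most $2M$, such that
\begin{itemize}
\item[(C1)] $X^j$ is multilinear and depends only on the $j$-th group of $m$ variables;
\item[(C2)] $Q_i$ has degree at most $1$ in each of $x_1,\dots,x_{i-1}$;
\item[(C3)] $V(x,X^1,X^2,X^3)=\sum_i(x_i^2-x_i)\,Q_i$.
\end{itemize}

\begin{fact}
\label{fact:unique}
Certificates are in bijection with satisfying assignments of $\varphi$.
\end{fact}
\begin{proof}
By (C3), the left side vanishes on $\{0,1\}^M$. With (C1), this says that all three $X^j$ are the multilinear extension of one satisfying assignment. Conversely, for such $X^j$ the left side has degree at most $2M$. Divide it by $x_1^2-x_1$, divide the remainder by $x_2^2-x_2$, and so on. The quotients satisfy (C2). The last remainder is multilinear and vanishes on the cube, so it is zero.

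For uniqueness of the quotients, suppose that $\sum_i(x_i^2-x_i)Q_i=0$ and (C2) holds. The terms with $i>1$ have degree at most $1$ in $x_1$, so $Q_1=0$. Continuing in this way, all $Q_i$ are zero.
\end{proof}

To check (C1) and (C2) locally, we attach derivatives. If $\varphi$ is satisfiable, let $g$ be its certificate, viewed as one vector-valued map, and let
\[
G^*=\big(g,\,(\partial_ig)_i,\,(\partial_j\partial_ig)_{i,j}\big):\FF^M\to\FF^L,
\]
where $L=O(M^4b)$. Since $q>2M$, conditions (C1) and (C2) say exactly that certain coordinates of $G^*$ vanish. We call these equations, together with (C3), the \emph{pointwise equations}.

\begin{definition}
A \emph{label} of a line $\ell=\{x+\tau v:\tau\in\FF\}$ is a map $a=(a^0,(a^1_i),(a^2_{ij})):\ell\to\FF^L$ of degree at most $2M$ in $\tau$ that satisfies the pointwise equations on $\ell$, as well as
\[
\frac{da^0}{d\tau}=\sum_iv_ia^1_i,\qquad\frac{da^1_i}{d\tau}=\sum_jv_ja^2_{ij}.
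\]
The label $G^*|_\ell$ is \emph{correct}, and all others are \emph{wrong}. If $\varphi$ is unsatisfiable, all labels are wrong.
\end{definition}

The definition does not depend on how $\ell$ is parametrized.

\begin{fact}
\label{fact:global}
Let $G:\FF^M\to\FF^L$ have degree at most $2M$. If $G|_\ell$ is a label for more than a $20M/q$ fraction of the lines, then $\varphi$ is satisfiable and $G=G^*$.
\end{fact}
\begin{proof}
At $\tau=0$, each condition on a label is a polynomial equation in $(x,v)$ of degree at most $7M$. It holds for more than a $10M/q$ fraction of all pairs $(x,v)$, so it holds identically by the Schwartz--Zippel lemma. Hence $G$ consists of a map and its first and second derivatives, and that map is a certificate. Apply Fact~\ref{fact:unique}.
\end{proof}

From here on, $x$ is a uniform point and $\ell,\ell'$ are independent uniform lines through $x$. We write $\mu$ for uniform measure. For every set $A$ of lines,
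\begin{equation}
\label{eq:mixing}
\mu(A)^2\le\Pr[\ell,\ell'\in A]\le\mu(A)\,(\mu(A)+1/q).
\end{equation}
Indeed, the walk $\ell\to x\to\ell'$ is positive semidefinite and has the same nonzero eigenvalues as the walk from a point to a line to a point. The latter stays in place with probability $1/q$ and otherwise moves to a uniform other point, so its second eigenvalue is at most $1/q$.

We use the low-degree test of Arora and Sudan in its standard list-decoding form; see \cite{HKSS24} for sharper parameters.

\begin{theorem}[\cite{AS03}]
\label{thm:ldt}
There is a constant $c_0\ge1$ with the following property. Let $0<\gamma\le1/2$ and $q\ge(M/\gamma)^{c_0}$. Let $f:\FF^M\to\FF$, and let each line $\ell$ carry a polynomial $P_\ell$ of degree at most $2M$. Then there are at most $\gamma^{-c_0}$ polynomials $g_i:\FF^M\to\FF$ of degree at most $2M$ such that
\[
\Pr\big[P_\ell(x)=f(x)\text{ and }f(x)\ne g_i(x)\text{ for all }i\big]\le\gamma .
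\]
\end{theorem}

The next lemma holds whether or not $\varphi$ is satisfiable, and this is what will make our instances resilient.

\begin{lemma}
\label{lem:wrong}
For every $\eps\in(0,1)$ there is $K_\eps$ such that the following holds when $q\ge K_\eps M^{c_0}$. If each line $\ell$ in a set $A$ is given one wrong label $a_\ell$, then
\[
\agr(A):=\Pr[\ell,\ell'\in A\text{ and }a_\ell(x)=a_{\ell'}(x)]<\eps .
\]
\end{lemma}
\begin{proof}
Suppose $\agr(A)\ge\eps$. Put $\gamma=\eps^2/18$ and $\eta=\gamma^{c_0+1}\le\eps/18$. Labels are vector-valued, so we first pass to a subset of $A$ on which all scalar projections can be decoded together.

For a linear functional $\lambda$ on $\FF^L$ and a polynomial $g$ of degree at most $2M$, let $A_{\lambda,g}=\{\ell\in A:\lambda a_\ell=g|_\ell\}$. On any other line of $A$, the functions $\lambda a_\ell$ and $g$ agree at no more than $2M$ points. Hence
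\[
\agr(A_{\lambda,g})+\agr(A\setminus A_{\lambda,g})\ge\agr(A)-4M/q .
\]
As long as some pair $(\lambda,g)$ splits $A$ into two parts of measure at least $\eta$, replace $A$ by the part with the larger ratio $\agr/\mu$. This ratio starts at $\eps$ or more and drops by at most $2M/(q\eta)$ in each of at most $1/\eta$ steps. For large $K_\eps$, the final set has ratio at least $\eps/2$. By \eqref{eq:mixing} it has $\mu(A)\ge\eps/3$, and so $\agr(A)\ge3\gamma$.

Fix $\lambda$. Let $f(x)$ be the most frequent value of $\lambda a_\ell(x)$ among the lines of $A$ through $x$. Then
\[
\Pr[\ell\in A\text{ and }\lambda a_\ell(x)=f(x)]\ge\agr(A)\ge3\gamma .
\]
Apply Theorem~\ref{thm:ldt}, with $P_\ell=\lambda a_\ell$ on $A$ and $P_\ell=0$ elsewhere. Some polynomial $g_\lambda$ in the list satisfies
\[
\Pr[\ell\in A\text{ and }\lambda a_\ell(x)=g_\lambda(x)]\ge2\eta .
\]
Thus $\mu(A_{\lambda,g_\lambda})\ge2\eta-2M/q\ge\eta$. As $A$ cannot be split further, $\mu(A\setminus A_{\lambda,g_\lambda})<\eta$.

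It follows that $g_\lambda+g_{\lambda'}-g_{\lambda+\lambda'}$ vanishes on lines of measure at least $\eps/3-3\eta\ge\eps/6$, and hence on at least that fraction of the points. So it is the zero polynomial. Since $\FF$ is a prime field, $\lambda\mapsto g_\lambda$ is linear. In other words, $g_\lambda=\lambda G$ for a single map $G$ of degree at most $2M$.

If $a_\ell\ne G|_\ell$, a random $\lambda$ detects this with probability at least $1/2$. Such lines of $A$ therefore have measure at most $2\eta$. So $G|_\ell$ is a wrong label for at least an $\eps/6$ fraction of all lines. This contradicts Fact~\ref{fact:global}.
\end{proof}

\subsection{A Matching Barrier}
\label{sec:hard}

We now turn labels into sets. Let $D\ge2$ be a power of two. Let $H$ be a $2D$-wise independent family of uniform hash functions $\FF^L\to[D]$, of size $(Dq^L)^{O(D)}$. A \emph{star} is a tuple $s=(x,\ell_1,\dots,\ell_D)$ of a point and $D$ lines through it, not necessarily distinct. An \emph{element} is a pair $(s,h)$ with $h\in H$. A label $a$ of the line $\ell$ \emph{covers} $(s,h)$ if
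\[
\ell=\ell_j\quad\text{and}\quad h(a(x))=j\quad\text{for some }j .
\]
Let $k$ be the number of lines. Every label covers a $1/k$ fraction of the elements. If $\varphi$ is satisfiable, each element is covered by exactly one correct label, that of $\ell_j$ for $j=h(G^*(x))$.

For a set $W$ of labels, let $\cov(W)$ be the set of elements they cover. The error term in the next lemma is proportional to $|W|$, so the lemma is meaningful even for a single label.

\begin{lemma}
\label{lem:cover}
For every $\delta>0$ there are $D$ and $K$ such that the following holds when $q\ge KM^{c_0}$. Let $W$ be a set of $wk$ wrong labels. If $\varphi$ is satisfiable, let $R$ be the set of elements covered by some $rk$ correct labels. Otherwise let $R$ be the set of all elements and $r=1$. Then
\[
(e-1)\,\mu(R\setminus\cov(W))-\mu(\cov(W))\ge r-(1+\delta)w .
\]
\end{lemma}
\begin{proof}
Let $W_\ell$ be the set of labels of $\ell$ in $W$. For a star $s$, let $w_s=\frac1D\sum_j|W_{\ell_j}|$ and $r_s=\Pr_h[(s,h)\in R]$. Let $\Psi_s$ be the left side of the claim with $\mu$ conditioned on $s$. The averages of $w_s$ and $r_s$ are $w$ and $r$, and always $\Psi_s\ge-1$. Put $w_s'=w_sD/(D-1)$.

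Call $s$ \emph{bad} if $w_s<2$ and one of the following occurs:
\begin{itemize}
\item[(i)] a label in $W_{\ell_j}$ and a label in $W_{\ell_{j'}}$ agree at $x$, for some $j\ne j'$;
\item[(ii)] $\varphi$ is satisfiable and a label in some $W_{\ell_j}$ takes the value $G^*(x)$ at $x$.
\end{itemize}
We claim that every other star satisfies $\Psi_s\ge r_s-w_s'$. If $w_s\ge2$, this follows from $\Psi_s\ge-1$. Otherwise the labels take at most $Dw_s<2D$ values at $x$. Each value belongs to one position $j$, and none equals $G^*(x)$. By the independence of $H$, the element is uncovered with probability at least $(1-1/D)^{Dw_s}\ge e^{-w_s'}$, independently of whether it lies in $R$. Thus
\[
\Psi_s\ge(e-1)\,r_s\,e^{-w_s'}-(1-e^{-w_s'})\ge r_s-w_s' .
\]
The last inequality is linear in $r_s$, and at $r_s=0$ and $r_s=1$ it is an instance of $e^y\ge1+y$.

On bad stars the claim fails by at most $2$, so it remains to bound their probability. A wrong label agrees with $G^*$ at no more than $2M$ points. Hence (ii) has probability at most $2MDw/q$.

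For (i), let $A$ be the set of lines with $1\le|W_\ell|\le2D$, so that $\mu(A)\le w$. Let $\nu$ be the probability that $\ell,\ell'\in A$ and that some labels in $W_\ell$ and $W_{\ell'}$ agree at $x$. By \eqref{eq:mixing}, $\nu\le w^2+w/q$. Keeping one random label from each $W_\ell$ and applying Lemma~\ref{lem:wrong} gives $\nu\le4D^2\eps$. Together these yield $\nu\le(2D\sqrt\eps+1/q)w$. Stars that are bad because of (i) have probability at most $D^2\nu$.

Averaging over stars proves the lemma with
\[
\delta=\frac1{D-1}+4D^3\sqrt\eps+\frac{2D^2+4MD}{q}.
\]
This is as small as we wish if we choose $D$, then $\eps$, then $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Put $B=3^z$. Choose $\delta\in(0,1/e)$ with $\delta(\rho-1)<\min\{\eps,\rho-\beta\}$, and a prime $q=\Theta(M^{c_0})$ large enough for Lemma~\ref{lem:cover}. We may assume that every line has a label, since otherwise $\varphi$ is unsatisfiable.

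The data points are the $n$ elements and the candidate centers are the labels. A label is at distance $1$ from the elements it covers and at distance $3$ from the others. Two distinct labels, or two distinct elements, are at distance $2$. This is a metric.

If $\varphi$ is unsatisfiable, Lemma~\ref{lem:cover} with $w\le1$ shows that any $k$ labels leave at least a $(1-\delta)/e$ fraction of the elements uncovered. Every clustering then costs at least $(\rho-\delta(\rho-1))n>(\rho-\eps)n$.

Suppose that $\varphi$ is satisfiable. Let $o(p)$ be the correct label covering $p$; this assignment has cost $n$. To prove resilience, let $\sigma\ne o$ be any assignment of the points to at most $k$ centers. Under any $\alpha$-perturbation, the cost of $\sigma$ minus the cost of $o$ is at least
\begin{equation}
\label{eq:excess}
E(\sigma)=\sum_{p:\,\sigma(p)\ne o(p)}\big(c(p,\sigma(p))-\beta\,c(p,o(p))\big).
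\end{equation}
We show that $E(\sigma)>0$. Let $W$ be the set of $wk$ wrong labels that $\sigma$ uses. Let $R$ be the set covered by the $rk$ correct labels that it does not use. Then $w\le r$. A term of \eqref{eq:excess} equals $1-\beta$ only if $p\in\cov(W)$, and all other terms equal $B-\beta>0$. If $r=0$, then $W$ is empty and we are done.

Let $r>0$, and put $u=\mu(R\setminus\cov(W))$ and $v=\mu(\cov(W))$, so that $u+v\ge r$. Every point of $R$ contributes a term to \eqref{eq:excess}. Using $B-\rho=(e-1)(\rho-1)$ and Lemma~\ref{lem:cover},
\begin{equation}
\label{eq:stable}
\begin{split}
E(\sigma)/n&\ge(B-\beta)u-(\beta-1)v\\
&=(\rho-1)\big((e-1)u-v\big)\\
&\qquad+(\rho-\beta)(u+v)\\
&\ge\big(\rho-\beta-\delta(\rho-1)\big)\,r>0 .
\end{split}
\end{equation}
So the instance is $\alpha$-perturbation resilient, and $\OPT=n$. We can thus decide $\varphi$ by running the supposed algorithm up to its time bound and computing the cost of its output.

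The instance has size, and is built in expected time, $q^{O(ML)}\mathrm{poly}(N)\le2^{O(m^6b)}\mathrm{poly}(N)$, where the hidden constants do not depend on $m$. For $m=\lceil\log_2N\rceil$ we have $b=1$, so a polynomial-time algorithm contradicts (A1). For constant $m$, the number $k\le q^{2M}$ is constant, so an $f(k)\,\mathrm{poly}$-time algorithm decides $\varphi$ in time $O(2^{O(m^6N/2^m)})$. For large $m$ this contradicts (A2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Part (i) combines Theorem~\ref{thm:main}(b) with \cite{OAI26}. For (ii), first let $\alpha>\rho+\eps$, and apply Lemma~\ref{lem:missed} to a $(\rho+\eps)$-approximation $S$. Then $\Gamma\le(\rho+\eps-1)\OPT$, so $\Delta\le\frac{\rho+\eps-1}{\alpha-1}\OPT$. All clusters outside $J$ have good centers in $S$.

Now let $\alpha<\rho$, and suppose that we can find $k$ centers $S$ that are good for a $\theta$ fraction of $\OPT$. Use the instance above, in which all optimal clusters have equal cost. By Lemma~\ref{lem:cover} with $r=w=1/k$, a wrong label misses at least a $\frac{1-\delta}{e-1}>\frac1e$ fraction of any optimal cluster. So the only good center for a cluster is its own correct label, and $S$ contains at least $\theta k$ correct labels.

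Call a line \emph{light} if $S$ contains at most $2/\theta$ of its labels. At least a $\theta/2$ fraction of the lines are light and have their correct label in $S$. Consider the probability that $\ell,\ell'$ are light and have labels in $S$ that agree at $x$. By \eqref{eq:mixing} it is at least $\theta^2/4$. If $\varphi$ is unsatisfiable, it is less than $\theta^2/4$ for every $S$, provided $q$ is large enough for Lemma~\ref{lem:wrong} to hold with error $\theta^4/16$. Computing this probability decides $\varphi$, contradicting (A1).
\end{proof}

Finally, we remove the Steiner points. The labels become data points, so the wrong ones need a cluster of their own.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
In this proof $B=2^z$ and $\rho=1+(B-1)/e$. Choose $\delta\in(0,1)$ with $\zeta:=\rho-\beta-\delta(\rho-1)>0$. The points are the labels, $\Lambda>k$ copies of each of the $n$ elements, a \emph{hub}, and $\Lambda'>k+1$ \emph{leaves}. A label is at distance $1$ from the copies of the elements it covers. The hub is at distance $1$ from all labels and leaves. All other distances between distinct points are $2$. We ask for $k+1$ clusters.

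Suppose that $\varphi$ is satisfiable. Let $o$ send the hub and the correct labels to themselves, each copy to the correct label covering it, and all other points to the hub. We show that $E(\sigma)>0$ for every $\sigma\ne o$ with at most $k+1$ centers. Every term of \eqref{eq:excess} is at least $-\beta$.

If $\sigma$ uses the hub as a center, define $w\le r$ as before. When $r=0$, the centers of $\sigma$ are those of $o$, and every term is positive. Otherwise $r\ge1/k$. At most $k$ copies are centers, so by the computation in \eqref{eq:stable} the copies contribute at least $\Lambda n\zeta/k-Bk$. Other negative terms come only from labels and from at most $k$ leaves. So $E(\sigma)>0$ for a polynomially large $\Lambda$. If $\sigma$ does not use the hub, then all but $k+1$ leaves contribute $B-\beta$ each, and a polynomially large $\Lambda'$ gives $E(\sigma)>0$. Thus the instance is resilient, and in its optimum every point other than a center pays $1$.

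Any solution of that cost must use the hub, and must cover all elements with at most $k$ labels. By Lemma~\ref{lem:cover} this is impossible when $\varphi$ is unsatisfiable. The two choices of $m$ in the proof of Theorem~\ref{thm:main}(b) complete the argument.
\end{proof}

\section{Open Problems}

The main question left open is whether the factor $k^{O(k)}$ in Theorem~\ref{thm:main}(a) can be removed. Corollary~\ref{cor:poly} shows that for $k$-median, polynomial-time algorithms begin to find good centers exactly at $1+2/e$. Our algorithm, however, guesses which of its current centers are the good ones. Can this be decided efficiently, or is the threshold of exact recovery in polynomial time strictly larger?

Without Steiner points, our results place the fixed-parameter threshold for $k$-median between $1+1/e$ and $1+2/e$, and we do not know its value. It would also be good to weaken (A1) to $\NP\ne{\bf RP}$, which seems to call for a composition of proof systems that preserves Lemma~\ref{lem:wrong}. Lastly, our lower bounds hold a fortiori when resilience is required only under perturbations that are metrics \cite{AMM17}, whereas Lemma~\ref{lem:missed} uses a perturbation that need not be one. Is the threshold the same under that weaker promise?

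\begin{thebibliography}{99}
\small

\bibitem{Ang18} H.~Angelidakis. Shortest path queries, graph partitioning and covering problems in worst and beyond worst case settings. PhD thesis, arXiv:1807.09389, 2018.

\bibitem{AMM17} H.~Angelidakis, K.~Makarychev, and Y.~Makarychev. Algorithms for stable and perturbation-resilient problems. In \emph{STOC}, 2017.

\bibitem{AS03} S.~Arora and M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica}, 23(3), 2003.

\bibitem{ABS12} P.~Awasthi, A.~Blum, and O.~Sheffet. Center-based clustering under perturbation stability. \emph{Inform. Process. Lett.}, 112, 2012. arXiv:1009.3594.

\bibitem{BHW20} M.-F.~Balcan, N.~Haghtalab, and C.~White. $k$-center clustering under perturbation resilience. \emph{ACM Trans. Algorithms}, 16(2), 2020.

\bibitem{BLiang16} M.-F.~Balcan and Y.~Liang. Clustering under perturbation resilience. \emph{SIAM J. Comput.}, 45(1), 2016.

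\bibitem{BW17} M.-F.~Balcan and C.~White. Clustering under local stability: bridging the gap between worst-case and beyond worst-case analysis. arXiv:1705.07157, 2017.

\bibitem{BR14} S.~Ben-David and L.~Reyzin. Data stability in clustering: a closer look. \emph{Theoret. Comput. Sci.}, 558, 2014.

\bibitem{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{BL12} Y.~Bilu and N.~Linial. Are stable instances easy? \emph{Combin. Probab. Comput.}, 21(5), 2012.

\bibitem{CIKP08} C.~Calabro, R.~Impagliazzo, V.~Kabanets, and R.~Paturi. The complexity of Unique $k$-SAT: an isolation lemma for $k$-CNFs. \emph{J. Comput. System Sci.}, 74(3), 2008.

\bibitem{CGKLL19} V.~Cohen-Addad, A.~Gupta, A.~Kumar, E.~Lee, and J.~Li. Tight FPT approximations for $k$-median and $k$-means. In \emph{ICALP}, 2019.

\bibitem{CS17} V.~Cohen-Addad and C.~Schwiegelshohn. On the local structure of stable clustering instances. In \emph{FOCS}, 2017.

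\bibitem{DRY11} S.~Dughmi, T.~Roughgarden, and Q.~Yan. From convex optimization to randomized mechanisms: toward optimal combinatorial auctions. In \emph{STOC}, 2011.

\bibitem{Feige98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45(4), 1998.

\bibitem{FKS19} Z.~Friggstad, K.~Khodamoradi, and M.~R.~Salavatipour. Exact algorithms and lower bounds for stable instances of Euclidean $k$-means. In \emph{SODA}, 2019.

\bibitem{GS06} O.~Goldreich and M.~Sudan. Locally testable codes and PCPs of almost-linear length. \emph{J. ACM}, 53(4), 2006.

\bibitem{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{GK99} S.~Guha and S.~Khuller. Greedy strikes back: improved facility location algorithms. \emph{J. Algorithms}, 31(1), 1999.

\bibitem{GLRSW24} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Parameterized inapproximability hypothesis under Exponential Time Hypothesis. In \emph{STOC}, 2024.

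\bibitem{HKSS24} P.~Harsha, M.~Kumar, R.~Saptharishi, and M.~Sudan. An improved line-point low-degree test. ECCC TR23-182, 2023.

\bibitem{JMS02} K.~Jain, M.~Mahdian, and A.~Saberi. A new greedy approach for facility location problems. In \emph{STOC}, 2002.

\bibitem{MM20} K.~Makarychev and Y.~Makarychev. Certified algorithms: worst-case analysis and beyond. In \emph{ITCS}, 2020.

\bibitem{OAI26} OpenAI. The approximation threshold for metric $k$-median. Preprint, September 2026. \url{github.com/openai/math}.

\bibitem{Par21} O.~Paradise. Smooth and strong PCPs. \emph{Comput. Complexity}, 30, 2021.

\bibitem{VV86} L.~G.~Valiant and V.~V.~Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.}, 47, 1986.

\end{thebibliography}

\end{document}
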